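\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\real}{\operatorname{Re}}
\newcommand{\imag}{\operatorname{Im}}

\begin{document}
\title[Critical zeros in degree two]{On the critical zeros of Euler products of degree two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a polynomial Euler product with a functional equation of degree two, whose coefficients have mean square one at the primes. We show that a proportion at least $(\log\log T)^{-1/2-o(1)}$ of the zeros of $F$ up to height $T$ lie on the critical line. The proof uses neither modularity nor any estimate for shifted convolution sums. The same bound holds from height $k$ onwards, up to any fixed power of $k$, for all but $O(k^{\varepsilon})$ of the Hecke eigenforms of weight $k$ and level one.
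\end{abstract}
\maketitle

\section{Introduction}

\subsection{Euler products of degree two}
Let $\mathcal{S}_2$ be the set of Dirichlet series $F$ with the following properties.
\begin{itemize}
\item For some $m\ge 1$ and $\real(s)>1$,
\begin{equation}\label{euler}
F(s)=\sum_{n\ge1}\frac{a(n)}{n^s}=\prod_p\prod_{j=1}^m\Big(1-\frac{\alpha_j(p)}{p^s}\Big)^{-1},\qquad |\alpha_j(p)|\le1 .
\end{equation}
\item The product of $F(s)$ and some power of $s-1$ is entire and of finite order.
\item There is a factor
\[
\gamma(s)=\omega\,c^{\,s}\prod_{j}\Gamma(\lambda_js+\eta_j),\qquad |\omega|=1,\quad c,\lambda_j>0,\quad \real(\eta_j)\ge0,\quad \sum_j\lambda_j=1,
\]
such that $\Xi(s)=\gamma(s)F(s)$ satisfies $\Xi(s)=\overline{\Xi(1-\bar s)}$.
\end{itemize}
These are the members of degree two of the Selberg class \cite{selberg92} that have a polynomial Euler product. The function $L(f,s)=\sum\lambda_f(n)n^{-s}$ attached to a holomorphic newform $f$ is one of them, by Deligne's theorem.

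Kaczorowski and Perelli classified the Selberg class in degrees below two \cite{kp1,kp2}, and in degree two for conductor one \cite{kp3}. Every $F\in\mathcal S_2$ is expected to be automorphic, but for general conductor this is open.

\subsection{The Rankin--Selberg condition}
We call $F$ \emph{normal} if
\begin{equation}\label{normal}
\sum_{p\le x}\frac{|a(p)|^2}{p}=\log\log x+O(1).
\end{equation}
The Rankin--Selberg method shows that $L(f,s)$ is normal. Selberg \cite{selberg92} conjectured \eqref{normal} for every primitive function in his class. We shall count zeros of odd order, and for this some condition is needed, since $\zeta(s)^2\in\mathcal S_2$ has none.

\subsection{The zeros of the $L$-function}
Let $N_F(T)$ be the number of non-trivial zeros of $F$ with ordinate in $(0,T]$. The argument principle gives
\[
N_F(T)\sim\frac{T}{\pi}\log T .
\]
Let $N_{F,0}(T)$ be the number of distinct zeros among these that lie on $\real(s)=\frac12$ and have odd order.

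\subsection{Mollifiers}
On the critical line at height $T$, the function $F$ is governed by a Dirichlet polynomial of length about $T$. This is the greatest length that the mean value theorem for Dirichlet polynomials can handle. After multiplication by a mollifier of length $T^{\nu}$, however small $\nu>0$ may be, the mean square contains the shifted convolution sums
\[
\sum_{h_1n_1-h_2n_2=q}a(n_1)\overline{a(n_2)},\qquad q\ne0 .
\]
For a cusp form, automorphy gives a power saving in these sums. No such estimate is known for a general $F\in\mathcal S_2$, so no positive value of $\nu$ is available.

\subsection{Proportions of zeros on the critical line}
For $\zeta(s)$, Hardy and Littlewood \cite{hl} found $\gg T$ critical zeros and Selberg \cite{selberg42} found a positive proportion. Degree one has seen much recent progress, including the proportion $2/3$ of \cite{af}. See \cite{sono} for an account of the zero-free half-planes and of the announced proof of the Riemann hypothesis. None of these results covers $\mathcal S_2$.

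In degree two, Hafner \cite{hafner} obtained a positive proportion for a fixed cusp form. Bernard \cite{bernard} made the proportion explicit, and K\"uhn, Robles and Zeindler \cite{krz} raised it with a mollifier made of several pieces. Andersen and Thorner \cite{at} lengthened the mollifier. Conrey, Farmer, Kwan, Lin and Turnage-Butterbaugh \cite{cfklt} more than doubled the earlier proportions and showed that Levinson's method succeeds for every $\nu>0$. All these arguments rest on shifted convolution sums, and they give nothing when $\nu=0$.

Without automorphy, the closest published result known to us is that of Mukhopadhyay, Srinivas and Rajkumar \cite{msr}. Under additional conditions on $F$, they show that there are infinitely many critical zeros.

\subsection{Lower bounds}
We show that Selberg's theorem very nearly survives at $\nu=0$. Write $\log_r$ for the $r$-fold iterated logarithm.

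\begin{theorem}\label{thm:main}
Let $F\in\mathcal S_2$ be normal and let $r\ge3$. For all large $T$,
\[
N_{F,0}(T)\gg_{F,r}\frac{N_F(T)}{\sqrt{\log\log T}\,\log_rT}.
\]
\end{theorem}

Because no off-diagonal terms occur, the proof is uniform in the gamma factor. It therefore applies to an individual form of weight $k$ at heights comparable with $k$.

\begin{theorem}\label{thm:weight}
Fix $\varepsilon>0$, $A\ge1$ and $r\ge3$, and let $k$ be large and even. All but $O(k^{\varepsilon})$ of the normalized Hecke cusp forms $f$ of weight $k$ and level one have the following property. For every $T\in[k,k^A]$, the function $L(f,s)$ has
\[
\gg_{\varepsilon,A,r}\frac{T\log T}{\sqrt{\log\log T}\,\log_rT}
\]
zeros of odd order on the critical line with ordinates in $[T,3T]$.
\end{theorem}

Both bounds fall short of a positive proportion. For a fixed cusp form they are weaker than Hafner's theorem, and they do not improve the constants of \cite{krz,cfklt}. What is new is the absence of automorphy in Theorem \ref{thm:main} and the uniformity in Theorem \ref{thm:weight}.

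\subsection{Proof techniques}
As in \cite{hl,selberg42}, we detect a sign change of Hardy's function $Z$ by comparing $|\int Z|$ with $\int|Z|$ over a short interval. Three observations replace the mollified second moment.

First, the terms $n$ with $\log(T/n)\asymp\Delta$ can be factorized. One factor is the Euler product over the primes with $\log p$ somewhat smaller than $\Delta$. The other is a sum over integers free of these primes. It has length less than $T$ and a small mean square.

Second, the logarithms of these Euler products behave like a random walk with about $\log\log T$ steps. With probability about $(\log\log T)^{-1/2}$ the walk ends near its maximum. In that case the terms with $n$ very close to $T$, which we cannot mollify, are harmless. We condition on this event by a polynomial weight in the small primes, in $r$ stages.

Third, what remains is a sum over integers without small prime factors. If $M$ is roughly the ratio of $\log T$ to the logarithm of its least prime, its mean absolute value is $\gg M^{1/4}$. Its short averages, and all the errors, have size about $M^{1/6}$.

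The splitting of Euler products into scales, with truncated exponentials, comes from Harper \cite{harper13} and Radziwi\l\l\ and Soundararajan \cite{rs}. Barrier events for these walks were used by Harper \cite{harper20} and by Arguin, Bourgade and Radziwi\l\l\ \cite{abr}. The exponent $1/4$ is that of the first absolute moment of $\zeta(s)$, due to Ramachandra; see also \cite{hb}.

\section{Results}
Throughout, $L=\log T$ and $\ell=\log\log T$. Both theorems follow from a statement in which no functional equation appears.

\begin{theorem}\label{thm:general}
Fix $m,B\ge1$ and $r\ge3$, and let $T$ be large. Let $a(n)$ be given by an Euler product \eqref{euler}, and suppose that
\begin{equation}\label{range}
\Big|\sum_{y<p\le x}\frac{|a(p)|^2}{p}-\log\frac{\log x}{\log y}\Big|\le B\qquad(\exp(\ell^2)\le y\le x\le T).
\end{equation}
Let $\theta$ and $Z$ be real functions on $[T,3T]$, with $\theta$ continuously differentiable, $|\theta'-L|\le B$, and $Z$ continuous. Suppose that
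\begin{equation}\label{afe}
\int_T^{3T}\Big|Z(t)-2\real\Big(e^{i\theta(t)}\sum_{n\le T}\frac{a(n)}{n^{1/2+it}}\Big)\Big|\,dt\le T\ell^B .
\end{equation}
Then $[T,3T]$ contains $\gg TL/(\sqrt{\ell}\,\log_rT)$ disjoint intervals on each of which $Z$ takes both positive and negative values.
\end{theorem}

Unless stated otherwise, implied constants and the meaning of ``large'' depend only on $m$, $B$ and $r$.

\subsection{The smoothing argument}
A \emph{rational polynomial} is a finite sum $C(t)=\sum_qc(q)q^{-it}$ over positive rationals $q$. We put $\|C\|^2=\sum|c(q)|^2$. The \emph{size} of $C$ is the largest numerator that occurs times the largest denominator that occurs. Size is submultiplicative.

We call $C$ \emph{$z$-smooth} if it involves only primes $p\le z$, and \emph{$z$-rough} if it involves only primes $p>z$. The same words are used for integers. A probability measure $\mu$ on $[T,2T]$ has \emph{level $(z,\Delta)$} if $d\mu$ is proportional to $Q(t)^2dt$, where $Q$ is a real-valued $z$-smooth rational polynomial of size at most $e^{\Delta/2}$.

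We normalize the Fourier transform by $g(u)=\int\widehat g(\xi)e^{i\xi u}d\xi$. Fix a smooth non-decreasing function $U$ with $U(u)=0$ for $u\le1$, $U(u)=1$ for $u\ge2$, and
\[
\widehat{U'}(\xi)\ll e^{-\sqrt{|\xi|}} .
\]
A bump function of Gevrey order less than two will serve as $U'$. Set
\[
V_z(t;\Delta)=\sum_{n\ z\text{-rough}}\frac{a(n)}{n^{1/2+it}}\,U\Big(\frac{\log(T/n)}{\Delta}\Big).
\]

The parameters of the $r$ stages are
\[
v_1=\ell,\qquad v_{j+1}=(\log v_j)^3,\qquad \Lambda_j=\lceil v_j^{12}\rceil,\qquad u_j=\tfrac12\sqrt{v_{j+1}}\ \ (j<r),\qquad u_r=1 .
\]
Thus $v_r\asymp(\log_{r+1}T)^3\to\infty$. Choose powers of two
\[
\Delta_0\asymp\Lambda_1^4,\qquad \Delta_j\asymp Le^{-v_{j+1}}\ \ (1\le j<r),\qquad \Delta_r\asymp L\Lambda_r^{-36},
\]
and put
\[
z_0=1,\qquad z_j=\exp(\Delta_j/\Lambda_j^3),\qquad V_j(t)=V_{z_j}(t;\Delta_j),\qquad M=\frac{L}{\Delta_r},\qquad h=\frac{M^{2/3}}{L}.
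\]
Then $2\Delta_{j-1}\le\Delta_j=o(L)$ and $h\le1/\Delta_j$. Also $\log\log z_j=\ell-v_{j+1}+O(\log v_j)$ for $1\le j<r$, while $\log\log z_r=\ell+O(\log v_r)$. Together with \eqref{range}, this gives for $1\le j\le r$
\begin{equation}\label{params}
\sum_{z_{j-1}<p\le z_j}\frac{|a(p)|^2}{p}\sim v_j,\qquad \sum_{z_{j-1}<p\le T}\frac1p\ll v_j,\qquad \log\frac{L}{\Delta_{j-1}}\ll v_j .
\end{equation}

\subsection{The main terms}
The first lemma carries out one stage. Complements are taken in $[T,2T]$.

\begin{lemma}\label{lem:stage}
Let $1\le j\le r$, and let $\mu_{j-1}$ have level $(z_{j-1},\Delta_{j-1})$. There are a measure $\mu_j$ of level $(z_j,\Delta_j)$, a measurable set $\G_j\subset[T,2T]$ and a continuous function $E_j$ without zeros such that:
\begin{enumerate}
\item[(a)] $\mu_j(\G_j^c)\ll_Av_j^{-A}$ for every fixed $A$;
\item[(b)] on $\G_j$ we have $d\mu_j\ll(\sqrt{v_j}/u_j)\,d\mu_{j-1}$ and $|E_j|\gg e^{\sqrt{v_j}}/v_j$;
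\item[(c)] uniformly for $0\le x\le h$,
\[
\int_{\G_j}\Big|\frac{V_{j-1}(t+x)}{E_j(t)}-V_j(t+x)\Big|\,d\mu_j(t)\ll\Lambda_j^2e^{u_j}M^{1/6}.
\]
\end{enumerate}
\end{lemma}

The second lemma concerns the polynomial left after the last stage. Let $\rho(x)=h^{-1}U'(1+x/h)$, which is a probability density on $[0,h]$.

\begin{lemma}\label{lem:last}
Let $\mu$ have level $(z_r,\Delta_r)$, and let $\phi$ be any measurable real function. Put
\[
K(t,x)=2\real\big(e^{i\phi(t)}T^{ix}V_r(t+x)\big),\quad I(t)=\int\rho(x)|K(t,x)|\,dx,\quad J(t)=\int\rho(x)K(t,x)\,dx .
\]
Then $\|V_r\|^2\ll\Lambda_r^3M$ and
\[
\int I\,d\mu\gg M^{1/4},\qquad \int I^2\,d\mu\ll\Lambda_r^3M,\qquad \int J^2\,d\mu\ll\Lambda_r^3M^{1/3}.
\]
\end{lemma}

\subsection{The shift parameter $x$ and the sign changes}
We deduce Theorem \ref{thm:general} from these lemmas and from Lemmas \ref{lem:mv} and \ref{lem:rough} below.

Let $d\mu_0=dt/T$. Apply Lemma \ref{lem:stage} for $j=1,\dots,r$ in turn, and put $\G=\G_1\cap\dots\cap\G_r$. The densities in (b) telescope, so
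\begin{equation}\label{density}
d\mu_r\ll\sqrt{v_j}\,d\mu_{j-1}\qquad\text{on }\G_j\cap\dots\cap\G_r .
\end{equation}
Split $\G^c$ according to the largest $j$ with $t\notin\G_j$. Then (a) and \eqref{density} give
\begin{equation}\label{bad}
\mu_r(\G^c)\ll_Av_r^{-A}.
\end{equation}

Let $E=E_1\cdots E_r$. With each $V_j$ evaluated at $t+x$ and each $E_j$ at $t$,
\[
\frac{V_0}{E}-V_r=\sum_{j=1}^r\frac{1}{E_{j+1}\cdots E_r}\Big(\frac{V_{j-1}}{E_j}-V_j\Big).
\]
We estimate the terms in $L^1(\G,\mu_r)$. The last one is $\ll\Lambda_r^2M^{1/6}$. For $j<r$ we have $\Lambda_j=\exp(O(v_{j+1}^{1/3}))$, so the $j$-th term is
\[
\ll\sqrt{v_{j+1}}\cdot v_{j+1}e^{-\sqrt{v_{j+1}}}\cdot\Lambda_j^2e^{\sqrt{v_{j+1}}/2}M^{1/6}\ll M^{1/6}.
\]

The sum in \eqref{afe} differs from $V_0$ only in terms with $Te^{-2\Delta_0}\le n\le T$. By Lemmas \ref{lem:mv} and \ref{lem:rough}, this difference has mean square $\ell^{O(1)}$. Hence $Z-2\real(e^{i\theta}V_0)$ has mean absolute value $\ell^{O(1)}$ on $[T,3T]$. On $\G$ we have $|E|\gg e^{\sqrt\ell}/\ell$ and $d\mu_r\ll\sqrt\ell\,d\mu_0$. So after division by $|E(t)|$ this error is $O(1)$ in $L^1(\G,\mu_r)$.

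Finally, $e^{i\theta(t+x)}=e^{i\theta(t)}T^{ix}+O(h)$ and $h\|V_r\|\ll1$. Taking $\phi=\theta+\arg E$ in Lemma \ref{lem:last}, we conclude that
\begin{equation}\label{compare}
\int_{\G}\Big|\frac{Z(t+x)}{|E(t)|}-K(t,x)\Big|\,d\mu_r(t)\ll\Lambda_r^2M^{1/6}\qquad(0\le x\le h).
\end{equation}

Let $\mathcal E$ be the set of $t\in\G$ for which $Z$ takes both signs on $[t,t+h]$. If $t\in\G\setminus\mathcal E$, then $\int\rho(x)|Z(t+x)|dx=|\int\rho(x)Z(t+x)dx|$, and so
\[
I(t)\le|J(t)|+2\int\rho(x)\Big|\frac{Z(t+x)}{|E(t)|}-K(t,x)\Big|\,dx .
\]
Lemma \ref{lem:last}, \eqref{compare} and the Cauchy--Schwarz inequality now give
\[
M^{1/4}\ll\int I\,d\mu_r\ll\Lambda_r^2M^{1/6}+\big(\Lambda_r^3M\big)^{1/2}\mu_r(\mathcal E\cup\G^c)^{1/2}.
\]
Since $M\asymp\Lambda_r^{36}$, the first term on the right is $o(M^{1/4})$. By \eqref{bad} it follows that $\mu_r(\mathcal E)\gg\Lambda_r^{-21}$. By \eqref{density}, the Lebesgue measure of $\mathcal E$ is $\gg T\Lambda_r^{-21}/\sqrt\ell$.

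A maximal $2h$-separated subset of $\mathcal E$ therefore has $\gg TL\Lambda_r^{-45}/\sqrt\ell$ elements. As $\Lambda_r^{45}$ is at most a power of $\log_{r+1}T$, it is $\ll\log_rT$. This proves Theorem \ref{thm:general}. \qed

\section{Preliminary tools}
Let $X_p$ be independent random variables, uniform on the unit circle. For an expression $C$ in the quantities $p^{-it}$, let $C^*$ be the result of replacing each $p^{-it}$ by $X_p$. If $C$ is a rational polynomial, then $\E|C^*|^2=\|C\|^2$. A translation of $t$ does not change the law of $C^*$.

\begin{lemma}\label{lem:mv}
If $C$ has size at most $N$, its mean square over any interval of length $T$ is $(1+O(N/T))\|C\|^2$. Suppose that $\mu$ has level $(z,\Delta)$ with $\Delta_0\le\Delta\le L/2$, and that $C$ is $z$-rough of size at most $Te^{-\Delta}$. Then, uniformly for real $x$,
\[
\int|C(t+x)|^2\,d\mu(t)=(1+o(1))\|C\|^2 .
\]
\end{lemma}

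\begin{proof}
The frequencies $\log q$ are at least $1/(2N)$ apart, so the first claim is the theorem of Montgomery and Vaughan \cite{mv}. For the second, apply it to $Q$ and to $Q(t)C(t+x)$. Both have size at most $Te^{-\Delta/2}$. Since $Q$ and $C$ involve disjoint sets of primes, the product has norm $\|Q\|\,\|C\|$.
\end{proof}

Applied to powers of $C$, the lemma shows that $\int|C|^{2q}d\mu\le2\,\E|C^*|^{2q}$ whenever $C$ is $z$-rough and $C^q$ has size at most $T^{1/2}$.

\begin{lemma}\label{lem:prob}
Let $Y=\sum_pY_p$ be a finite sum of independent complex random variables of mean zero, with $|Y_p|\le c_p$ and $s^2=\sum c_p^2$.
\begin{enumerate}
\item[(a)] We have $(\E|Y|^q)^{1/q}\ll s\sqrt q$ for $q\ge1$, and $\E e^{4|Y|}\ll e^{O(s^2)}$.
\item[(b)] Suppose that the $Y_p$ are real and symmetric, that $\sum c_p^3\ll1$, and that $\E Y^2\asymp v$ with $v$ large. Then for $1\le u\le\sqrt v$,
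\[
\PP\Big(Y\ge\sqrt v\ \text{ and }\ \sum_{p>y}Y_p\ge-u\ \text{ for all }y\Big)\gg\frac{u}{\sqrt v}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from Hoeffding's inequality for the real and imaginary parts.

For (b), order the primes decreasingly. By L\'evy's reflection inequality, the probability that some partial sum is less than $-u$ is at most $2\PP(Y<-u)=1-\PP(|Y|\le u)$. By the Berry--Esseen theorem, the distribution function of $Y$ is within $O(v^{-3/2})$ of that of a centred Gaussian with the same variance. Thus $\PP(|Y|\le u)\gg u/\sqrt v$ and $\PP(Y\ge\sqrt v)\gg1$. The two events in the statement are increasing in every $Y_p$. By Harris's inequality \cite{harris}, the probability of their intersection is at least the product of their probabilities.
\end{proof}

\begin{lemma}\label{lem:rough}
Assume \eqref{euler} and \eqref{range}. Let $\exp(\ell^2)\le y\le T$, and let $\mathcal I$ be an interval of length $D\ge\log y$. Then
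\[
\sum_{\substack{n\le T,\ n\ y\text{-rough}\\ \log n\in\mathcal I}}\frac{|a(n)|^2}{n}\ll\frac{D}{\log y}.
\]
Moreover, $\sum_{n\le x}|a(n)|^2\ll x\,\ell^{O(1)}(1+L^{-1}\log x)^{m^2}$ for all $x\ge1$.
\end{lemma}

\begin{proof}
For a multiplicative function $0\le g\le\tau_m^2$ and $x\ge2$, one has \cite[Chapter III.3]{tenenbaum}
\[
\sum_{n\le x}g(n)\ll\frac{x}{\log x}\exp\Big(\sum_{p\le x}\frac{g(p)}{p}\Big).
\]
Take $g=|a|^2$, restricted to the $y$-rough integers. By \eqref{range}, the right side is $\ll x/\log y$ for $y\le x\le T$. So the terms $n>1$ contribute $O(1/\log y)$ for each unit interval of $\log n$. The term $n=1$ contributes at most $1\le D/\log y$.

For the last claim take $g=|a|^2$. The primes up to $\exp(\ell^2)$ contribute $O(\log\ell)$ to the exponent, and for $p>T$ we use $|a(p)|\le m$.
\end{proof}

For $F\in\mathcal S_2$ write $\gamma(\frac12+it)=|\gamma(\frac12+it)|e^{i\theta(t)}$ with $\theta$ continuous. Hardy's function $Z(t)=e^{i\theta(t)}F(\frac12+it)$ is real and analytic.

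\begin{lemma}\label{lem:afe}
Let $F\in\mathcal S_2$ satisfy \eqref{range}. Then $\theta'=L+O(1)$ on $[T,3T]$, and the left side of \eqref{afe} is $\ll T\ell^{O(1)}$. The constants may depend on $F$. If $F=L(f,\cdot)$ with $f$ a Hecke cusp form of level one and weight $k\le T$, they depend only on $B$.
\end{lemma}

\begin{proof}
Put $s=\frac12+it$ and $g_t(w)=\gamma(s+w)/\gamma(s)$. Since $\sum\lambda_j=1$, Stirling's formula gives $\theta'(t)=L+O(1)$ and
\[
g_t(w)\ll T^{\real(w)}e^{O(|w|)}\qquad(-\tfrac14\le\real(w)\le1).
\]
These estimates are uniform for $\gamma(s)=\omega(2\pi)^{-s}\Gamma(s+\frac{k-1}2)$ with $k\le T$. Indeed $(\gamma'/\gamma)(s+w)=L+O(1)$ for $|w|\le T/2$, and $g_t(w)\ll e^{O(T)}$ in the rest of the strip.

Move the integral of $\Xi(s+w)e^{w^2}/w$ from $\real(w)=1$ to $\real(w)=-1$ and use the functional equation. The possible poles of $\Xi$ at $0$ and $1$ contribute negligibly. We obtain
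\[
Z(t)=2\real\Big(\frac{e^{i\theta(t)}}{2\pi i}\int_{(1)}g_t(w)\sum_{n\ge1}\frac{a(n)}{n^{s+w}}\,e^{w^2}\frac{dw}{w}\Big)+O(1).
\]
For the terms $n\le T$, move the line to $\real(w)=-\frac14$. The residue at $w=0$ is the sum in \eqref{afe}.

In the two remaining integrals we use $\int_T^{3T}|\sum c_nn^{-it}|^2dt\ll\sum(T+n)|c_n|^2$ from \cite{mv}. For fixed $w$, the mean squares in $t$ of $T^{\real(w)}$ times the two Dirichlet series are
\[
\ll T^{-1/2}\sum_{n\le T}\frac{|a(n)|^2}{n^{1/2}}\qquad\text{and}\qquad\ll T\sum_{n>T}\frac{|a(n)|^2}{n^2}.
\]
Both are $\ll\ell^{O(1)}$ by Lemma \ref{lem:rough}. Integration over $w$ finishes the proof.
\end{proof}

\section{Evaluation of the weighted mean value integrals}
In \S\S\ref{sec:weight}--\ref{sec:factor} we prove Lemma \ref{lem:stage}. We abbreviate
\[
v=v_j,\quad u=u_j,\quad \Lambda=\Lambda_j,\quad \mu=\mu_{j-1},\quad z=z_{j-1},\quad z_+=z_j,\quad \Delta_-=\Delta_{j-1},\quad \Delta_+=\Delta_j .
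\]
Let $\mathcal Y$ consist of the numbers $\exp(\Delta/\Lambda^3)$, where $\Delta$ runs over the powers of two in $[\Delta_-,\Delta_+]$. By \eqref{params} it has $O(v)$ elements. They exceed both $z$ and $\exp(\ell^2)$, and the largest is $z_+$. For $y\in\mathcal Y$ set
\[
G_y(t)=\real\sum_{z<p\le y}\frac{a(p)}{p^{1/2+it}},\qquad P_y(t)=\sum_{z<p\le y}\ \sum_{1\le k\le\Lambda}\frac{\alpha_1(p)^k+\dots+\alpha_m(p)^k}{k\,p^{k(1/2+it)}} .
\]
We take $E_j=\exp(P_{z_+})$.

\subsection{The weight}\label{sec:weight}
Consider the conditions
\[
G_{z_+}\ge\sqrt v,\qquad G_{z_+}-G_y\ge-u\quad(y\in\mathcal Y).
\]
Write them as $H_k\ge A_k$ for $1\le k\le n$, where $n\ll v$. The function
\[
\varphi_k(x)=U(x-A_k+2)-U(x-v^2+1)
\]
takes values in $[0,1]$, equals $1$ on $[A_k,v^2]$, and vanishes for $x\le A_k-1$. It is the convolution of $U'$ with the indicator of an interval, so $\widehat{\varphi_k}(\xi)\ll v^2e^{-\sqrt{|\xi|}}$. Put $\Phi(t)=\prod_k\varphi_k(H_k(t))$.

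By Lemma \ref{lem:prob}(a), the probability that some $H_k^*$ exceeds $v^2$ is $O(v^{-2})$. Hence \eqref{params} and Lemma \ref{lem:prob}(b) give
\begin{equation}\label{mass}
\E(\Phi^*)^2\gg u/\sqrt v .
\end{equation}

We now approximate $\Phi$ by a polynomial. By Fourier inversion,
\[
\Phi=\int_{\R^n}e^{iH_\xi}\prod_k\widehat{\varphi_k}(\xi_k)\,d\xi,\qquad H_\xi=\sum_k\xi_kH_k .
\]
Define $Q_+$ by restricting the integral to $\max_k|\xi_k|\le v^4$ and replacing $e^{iH_\xi}$ by its Taylor polynomial of degree $\Lambda-1$. Then $Q_+$ is a real-valued rational polynomial in the primes of $(z,z_+]$, of size at most $z_+^{2\Lambda}$.

The integral of $\prod_k|\widehat{\varphi_k}|$ is at most $e^{O(v\log v)}$, so the restriction changes $\Phi$ by $O(e^{-v^2/2})$. The Taylor remainder is at most $|H_\xi|^\Lambda/\Lambda!$. In the restricted range, Lemma \ref{lem:prob}(a) applies to $H_\xi^*$ with $s^2\ll v^{11}$. Therefore
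\[
\frac{\|H_\xi^\Lambda\|}{\Lambda!}\le\big(O(s/\sqrt\Lambda)\big)^\Lambda\le e^{-\Lambda}.
\]
By Lemma \ref{lem:mv} and Minkowski's inequality,
\begin{equation}\label{approx}
\int|\Phi-Q_+|^2\,d\mu\ll e^{-v^2},\qquad \E|\Phi^*-Q_+^*|^2\ll e^{-v^2}.
\end{equation}
From \eqref{mass}, \eqref{approx} and Lemma \ref{lem:mv} we obtain
\begin{equation}\label{mass2}
\int Q_+^2\,d\mu\gg\|Q_+\|^2\gg u/\sqrt v .
\end{equation}
Let $\mu_j$ be the probability measure proportional to $Q_+^2\,d\mu$. It has level $(z_+,\Delta_+)$, because $e^{\Delta_-/2}z_+^{2\Lambda}\le e^{\Delta_+/2}$.

\subsection{Bounding the exceptional set}
Call $t$ \emph{regular} if, for every $y\in\mathcal Y$,
\begin{equation}\label{regular}
|P_y(t)|\le\frac{\Lambda}{20},\qquad \sup_{|x|\le1/\log y}|P_y'(t+x)|\le\Lambda\log y,\qquad |\real P_y(t)-G_y(t)|\le\log v .
\end{equation}
Take $q=\lceil\log v\rceil$. By Lemmas \ref{lem:mv} and \ref{lem:prob}(a), the norms in $L^{2q}(\mu)$ of any translates of $P_y$, $P_y'$, $P_y''$ and $\real P_y-G_y$ are respectively
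\[
\ll\sqrt{qv},\qquad\ll\sqrt q\log y,\qquad\ll\sqrt q\,(\log y)^2,\qquad\ll\sqrt q .
\]
The supremum in \eqref{regular} is at most the integral of $|P_y'(t+x)|\log y+|P_y''(t+x)|$ over $|x|\le1/\log y$. Its norm is therefore $\ll\sqrt q\log y$. By Markov's inequality, the irregular $t$ have $\mu$-measure
\[
\ll v\big(O(1/\log v)\big)^{q}\ll_Av^{-A}.
\]

Let $\G_j$ be the set of regular $t$ with $\Phi(t)>0$ and $|Q_+(t)|\le2$. If $\Phi(t)=0$ or $|Q_+(t)|>2$, then $Q_+(t)^2\le4|\Phi(t)-Q_+(t)|^2$. Hence \eqref{approx}, \eqref{mass2} and the bound for irregular $t$ prove part (a) of Lemma \ref{lem:stage}. The density bound in (b) follows from \eqref{mass2}.

On $\G_j$ we have $G_{z_+}\ge\sqrt v-1$ and $G_y\le G_{z_+}+u+1$. By the last condition in \eqref{regular}, this gives the rest of (b), and also
\begin{equation}\label{maximum}
\mathcal N(t):=\max\Big(1,\ \max_{y\in\mathcal Y}|e^{P_y(t)}|\Big)\ll v^2e^u|E_j(t)|\qquad(t\in\G_j).
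\end{equation}

\subsection{The dyadic pieces and their reduction to a Fourier integral}\label{sec:factor}
Let $W(x)=U(x)-U(x/2)$. This function is supported in $[1,4]$, and $\widehat W(\xi)\ll e^{-\sqrt{|\xi|}}$. Define $S_z(t;\Delta)$ like $V_z(t;\Delta)$, with $W$ in place of $U$. With $\Delta$ running over powers of two,
\begin{equation}\label{dyadic}
V_{j-1}(t)=\sum_{\Delta_-\le\Delta\le L}S_z(t;\Delta),\qquad V_j(t)=\sum_{\Delta_+\le\Delta\le L}S_{z_+}(t;\Delta).
\end{equation}
Fix $\Delta$ in the first sum, and put $y=\exp(\min(\Delta,\Delta_+)/\Lambda^3)\in\mathcal Y$. We claim that for $0\le x\le h$,
\begin{equation}\label{piece}
\int_{\G_j}\frac{|S_z(t+x;\Delta)-e^{P_y(t)}S_y(t+x;\Delta)|}{\mathcal N(t)}\,d\mu(t)\ll M^{1/6}.
\end{equation}

Below, $d$ runs over the integers composed of primes in $(z,y]$. Write
\[
D(t)=\sum_{0\le k<\Lambda}\frac{P_y(t)^k}{k!}=\sum_d\frac{\delta(d)}{d^{1/2+it}} .
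\]
This polynomial has length at most $y^{\Lambda^2}\le e^{\Delta/\Lambda}$. The random Euler product $(\sum_da(d)d^{-1/2-it})^*$ equals $e^{P_y^*}(1+O(2^{-\Lambda/2}))$. Also $|e^{P_y^*}-D^*|\le e^{|P_y^*|}|P_y^*|^\Lambda/\Lambda!$. By Lemma \ref{lem:prob}(a) with $s^2\ll v$ and the Cauchy--Schwarz inequality,
\begin{equation}\label{coeff}
\sum_d\frac{|a(d)-\delta(d)|^2}{d}\ll e^{-\Lambda/2},\qquad \|D\|\le e^{O(v)}.
\end{equation}

Each $z$-rough integer is uniquely of the form $dn$ with $n$ $y$-rough. In $S_z(t;\Delta)$, replace $a(dn)=a(d)a(n)$ by $\delta(d)a(n)$. The difference is a $z$-rough polynomial of length at most $Te^{-\Delta}$. Its norm is at most $e^{-\Lambda/4+O(v)}$, by \eqref{coeff} and \eqref{params}. By Lemma \ref{lem:mv} it contributes $O(1)$ to \eqref{piece}.

After this replacement $d\le e^{\Delta}$, so only those $n$ occur which appear in
\[
R(t)=\sum_{\substack{Te^{-5\Delta}\le n\le Te^{-\Delta}\\ n\ y\text{-rough}}}\frac{a(n)}{n^{1/2+it}} .
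\]
Lemma \ref{lem:rough} gives $\|R\|^2\ll\Delta/\log y\le e^{O(v)}$. Apply Fourier inversion to $W$ in both $S_z$ and $S_y$. The numerator in \eqref{piece} becomes the absolute value of
\[
\int\widehat W(\xi)\,T^{i\xi/\Delta}\big(D(t+w)-e^{P_y(t)}\big)R(t+w)\,d\xi,\qquad w=x+\frac{\xi}{\Delta}.
\]
Lemma \ref{lem:mv} applies to $D$ and $R$ separately. By the Cauchy--Schwarz inequality, the range $|\xi|>\Lambda$ contributes $\ll\Lambda e^{-\sqrt\Lambda+O(v)}\ll1$ to \eqref{piece}.

Now let $|\xi|\le\Lambda$ and $t\in\G_j$. Since $h\le1/\Delta_+$, we have $|w|\le2/(\Lambda^2\log y)$. By \eqref{regular},
\[
|P_y(t+w)-P_y(t)|\le\Lambda|w|\log y\le1,\qquad |P_y(t+w)|\le\Lambda/10 .
\]
The second inequality implies $D(t+w)=e^{P_y(t+w)}(1+O(e^{-\Lambda}))$. Therefore
\[
D(t+w)-e^{P_y(t)}\ll\mathcal N(t)\big(\Lambda|w|\log y+e^{-\Lambda}\big).
\]
So the range $|\xi|\le\Lambda$ contributes to \eqref{piece} an amount
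\[
\ll\Big(\Lambda\Big(h+\frac1\Delta\Big)\log y+e^{-\Lambda}\Big)\Big(\frac{\Delta}{\log y}\Big)^{1/2}\ll h\sqrt{L\Delta_r}+1\ll M^{1/6}.
\]
Here we used $\log y\le\min(\Delta,\Delta_r)/\Lambda^3$ and $\Delta\le L$. This proves \eqref{piece}.

We sum \eqref{piece} over the $O(v)$ values of $\Delta$. For $\Delta\ge\Delta_+$ we have $y=z_+$, and by \eqref{dyadic} the terms $e^{P_y(t)}S_y(t+x;\Delta)$ add up to $E_j(t)V_j(t+x)$. For $\Delta<\Delta_+$, Lemma \ref{lem:rough} gives $\|S_y(\cdot\,;\Delta)\|\ll\Lambda^{3/2}$, and we put these terms into the error. Thus
\[
\int_{\G_j}\frac{|V_{j-1}(t+x)-E_j(t)V_j(t+x)|}{\mathcal N(t)}\,d\mu(t)\ll v\Lambda^{3/2}M^{1/6}.
\]
Part (c) follows from this, \eqref{maximum} and the density bound in (b), since $v^{7/2}\le\Lambda^{1/2}$. The proof of Lemma \ref{lem:stage} is complete. \qed

\subsection{The mean values of $I$ and $J$}
We turn to Lemma \ref{lem:last}. Write $V=V_r$, $z=z_r$ and $\Lambda=\Lambda_r$, so that $\log z=L/(M\Lambda^3)$.

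Lemma \ref{lem:rough} gives $\|V\|^2\ll\Lambda^3M$, and the bound for $\int I^2d\mu$ follows from Lemma \ref{lem:mv}. The polynomial $\int\rho(x)T^{ix}V(t+x)dx$ is obtained from $V$ by multiplying its $n$-th coefficient by a quantity that is $O(1/(1+h\log(T/n)))$. Apply Lemma \ref{lem:rough} on intervals of length $1/h$. The squared norm of this polynomial is then $\ll1/(h\log z)=\Lambda^3M^{1/3}$, which gives the bound for $\int J^2d\mu$.

For the lower bound, put
\[
y=\exp(L/\Lambda^3),\qquad Y(t)=\imag\sum_{z<p\le y}\frac{a(p)}{p^{1/2+it}} .
\]
If $|w|=1$, then $|2\real(wV)|=|V+\bar w^2\overline V|\ge\real(Ve^{-iY})+\real(w^2Ve^{iY})$. Consequently
\begin{equation}\label{lower}
I(t)\ge\real\int\rho(x)\,(Ve^{-iY})(t+x)\,dx-\Big|\int\rho(x)\,T^{2ix}(Ve^{iY})(t+x)\,dx\Big| .
\end{equation}

In the second term we integrate by parts seven times, integrating $T^{2ix}V(t+x)$ and differentiating $\rho(x)e^{iY(t+x)}$. Each integration divides the $n$-th coefficient of $V$ by $i\log(T^2/n)$, which has modulus at least $L$. For fixed $k,q\ge1$, the norm of any translate of $Y^{(k)}$ in $L^{q}(\mu)$ is $\ll(\log y)^k$, by Lemmas \ref{lem:mv} and \ref{lem:prob}(a). Also $\int|\rho^{(k)}|\ll h^{-k}\le(\log y)^k$. By H\"older's inequality, the $\mu$-integral of the second term is
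\[
\ll\|V\|\Big(\frac{\log y}{L}\Big)^7\ll\Lambda^{39/2-21}\ll1 .
\]

For the first term, fix $x$. Let $C$ be the Taylor polynomial of $e^{-iY}$ of degree $\Lambda-1$ in $Y$. Lemma \ref{lem:prob}(a) applies to $Y^*$ with $s^2\ll\log M$. As in \S\ref{sec:weight}, replacing $e^{-iY}$ by $C$ costs $O(e^{-\Lambda}\|V\|)=O(1)$, both under $\mu$ and for the random variables.

Let $d\mu$ be proportional to $Q^2dt$. The polynomial $Q(t)^2C(t+x)$ has size $T^{o(1)}$, and its coefficients have absolute sum at most $T^{o(1)}\|Q\|^2$. The coefficients of $V$ have absolute sum at most $T^{1/2+o(1)}$. If $q$ has denominator $T^{o(1)}$ and $nq\ne1$, then $|\log(nq)|\ge T^{-o(1)}$. We may therefore integrate term by term. Since $Q^*$ is independent of $V^*C^*$, we find
\begin{equation}\label{model}
\int(Ve^{-iY})(t+x)\,d\mu(t)=\E\big(V^*e^{-iY^*}\big)+O(1).
\end{equation}

Write $a(p)/\sqrt p=r_pe^{i\psi_p}$ with $r_p\ge0$. By the integral formula for the Bessel function $J_k$,
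\[
g_p(k):=\frac{a(p^k)}{p^{k/2}}\,\E\Big(X_p^k\exp\big(-i\imag(r_pe^{i\psi_p}X_p)\big)\Big)=\frac{a(p^k)}{p^{k/2}}\,e^{-ik\psi_p}J_k(r_p).
\]
Hence
\[
g_p(0)=1-\tfrac14r_p^2+O(p^{-2}),\qquad g_p(1)=\tfrac12r_p^2+O(p^{-2}),\qquad |g_p(k)|\le(m^2/p)^k .
\]
The expectation in \eqref{model} equals
\[
\sum_nU\Big(\frac{\log(T/n)}{\Delta_r}\Big)\prod_{z<p\le y}g_p(\operatorname{ord}_pn),
\]
where $n$ runs over the integers composed of primes in $(z,y]$. The factor $U$ equals $1$ for $n\le T^{1/2}$. By Rankin's trick with exponent $1/\log y$, the terms with $n>T^{1/2}$ have absolute sum at most $e^{-\Lambda^3/2}M^{O(1)}$, with or without this factor. So the expectation is
\[
\prod_{z<p\le y}\Big(1+\frac{|a(p)|^2}{4p}+O(p^{-2})\Big)+O(1).
\]
Since $\log y/\log z=M$, its real part is $\gg M^{1/4}$ by \eqref{range}. Together with \eqref{lower} and \eqref{model}, this proves Lemma \ref{lem:last}. \qed

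\section{Applications and situation of a positive proportion}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Condition \eqref{normal} gives \eqref{range}. After enlarging $B$, Lemma \ref{lem:afe} gives the other hypotheses of Theorem \ref{thm:general} for Hardy's function. An interval on which this analytic function takes both signs contains a zero of odd order. It remains to replace $T$ by $T/3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weight}]
Let $\delta>0$ be small. By the density theorem of Lau and Wu \cite{lauwu}, the number of $f$ for which $L(\operatorname{sym}^2f,s)$ has a zero with $\real(s)\ge1-\delta$ and $|\imag(s)|\le k^\delta$ is $O_\delta(k^{c_0\delta})$, where $c_0$ is absolute. Choose $\delta\le\varepsilon/c_0$ and discard these forms.

For the remaining forms, we use the explicit formula \cite[Chapter 5]{ik} truncated at height $\min(x,k^\delta)$. With Deligne's bound it gives
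\[
\sum_{p\le x}(\lambda_f(p)^2-1)\log p\ll\big(x^{1-\delta}+xk^{-\delta}\big)\log^3(kx).
\]
For $\exp(\ell^2)\le x\le T$ and $k\le T\le k^A$, the right side is $\ll x^{1-\delta/(2A)}$. Partial summation yields \eqref{range}, with $B$ depending only on $\delta$ and $A$. The uniform case of Lemma \ref{lem:afe} and Theorem \ref{thm:general} with $m=2$ complete the proof.
\end{proof}

\begin{remark}
The factor $\sqrt{\log\log T}$ is the cost of the conditioning in \eqref{mass}. We expect that it cannot be removed from Theorem \ref{thm:general}, whose hypotheses allow random multiplicative coefficients, but we have not proved this. Whether every normal $F\in\mathcal S_2$ has a positive proportion of its zeros on the critical line remains open.

The argument does not distinguish simple zeros from zeros of higher odd order. Nor does it reach degree three, where the approximate functional equation has length $T^{3/2}$ and Lemma \ref{lem:mv} no longer applies.
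\end{remark}

\end{document}
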